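\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Coll}{{\rm Coll}}
\newcommand{\Add}{{\rm Add}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\force}{\Vdash}
\newcommand{\restr}{{\upharpoonright}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title[The Super Tree Property Almost Everywhere]{The Super Tree Property Everywhere Except at Double Successors of Aleph Fixed Points}
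\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if there is a model of ZFC with an inaccessible limit of supercompact cardinals, then there is a model of ZFC where every regular cardinal above $\aleph_1$ has the super tree property, except for the double successors of the fixed points of the aleph function. In this model the fixed points are exactly the uncountable strong limit cardinals and the Singular Cardinals Hypothesis holds, so each exception is imposed by Specker's theorem.
\end{abstract}

\maketitle

\section{Introduction}

The strong and the super tree properties are two-cardinal versions of the tree property; the definitions are recalled in \S\ref{sec:def}. They are what remains of strong compactness and supercompactness once inaccessibility is dropped.

\medskip

\noindent{\bf Theorem:} (Jech \cite{Jech73}, Magidor \cite{Magidor}; see \cite{Weiss}) Among inaccessible cardinals, the strong tree property is equivalent to strong compactness and the super tree property to supercompactness.

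\medskip

Weiss \cite{Weiss} showed that $\aleph_2$ can have the super tree property. This raised the analogue of Magidor's problem on the usual tree property: can \emph{all} regular cardinals above $\aleph_1$ have the strong, or the super, tree property? (See \cite{Fontanella, HS, LH}.) The following are consistent relative to large cardinals.

\begin{enumerate}
\item (Fontanella \cite{FontanellaSmall}, Unger \cite{UngerCF}) The super tree property holds at $\aleph_n$ for all $n\geq 2$.
\item (Fontanella \cite{Fontanella}) The strong tree property holds at $\aleph_{\omega+1}$.
\item (Hachtman and Sinapova \cite{HS}) The super tree property holds at $\aleph_{\omega+1}$.
\item (Adkisson \cite{Adkisson}) The conclusions of (1) and (2) hold together.
\item (Adkisson \cite{Adkisson26}) The super tree property holds on any given countable initial segment of the successors of singular cardinals.
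\item (Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{CHMNSU}) The usual tree property holds at all regular cardinals from $\aleph_2$ to a few steps past $\aleph_{\omega^2}$.
\end{enumerate}

There is one classical restriction. By Specker \cite{Specker}, the tree property fails at $\nu^+$ when $\nu^{<\nu}=\nu$. Under the Singular Cardinals Hypothesis (SCH), it therefore fails at $\mu^{++}$ for every singular strong limit $\mu$. We prove that the super tree property can hold everywhere else.

\medskip

\noindent{\bf Theorem:} If there is a model of ZFC with an inaccessible limit of supercompact cardinals, then there is a model of ZFC $+$ SCH in which
\begin{enumerate}
\item the uncountable strong limit cardinals are the fixed points $\mu=\aleph_\mu$;
\item a regular cardinal $\kappa\geq\aleph_2$ has the super tree property if and only if it is not the double successor of a fixed point.
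\end{enumerate}

\medskip

In particular, the super tree property holds simultaneously at all successors of singular cardinals and at all regular cardinals between $\aleph_1$ and the first fixed point. Under SCH the double successors of strong limit cardinals cannot be added. Whether they can be added when SCH fails is not settled here.

The theorem does not come from checking two-cardinal properties in the models built for the usual tree property. Those models use Mitchell's method \cite{Mitchell}, which alternates Cohen forcing and closed collapses. We show in Proposition \ref{obstruction} that adding $\lambda$ Cohen reals and then a Cohen subset of $\lambda$ destroys the strong tree property at \emph{every} regular cardinal in $[\aleph_2,\lambda]$. So the natural step for treating $\lambda^+$ undoes the work done below it. We replace Cohen forcing by products of generalized Silver forcing, and we prove two preservation theorems for the resulting iteration. The first (Theorem \ref{fusion}) handles successors of regular cardinals by a fusion argument. The second (Theorem \ref{narrow}) handles successors of singular cardinals of every cofinality, with no need to select a special collapse as in \cite{Neeman, Fontanella}.

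The term forcings, and their absorption into a collapse, follow Abraham \cite{Abraham}, Cummings and Foreman \cite{CF} and Neeman \cite{Neeman}. Fusion guided by a diamond sequence is due to Kanamori \cite{KanamoriSacks}. The tree of conditions in Theorem \ref{narrow} adapts the branch lemma of Magidor and Shelah \cite{MS}, and the passage from few branches to an ineffable one is taken from \cite{HS}.

\section{Preliminaries and Notation}

We refer to \cite{Jech} for basic set theory, to \cite{Kanamori} for large cardinals and to \cite{Cummings} for forcing and embeddings. We write $p\leq q$ when $p$ is stronger than $q$, and $p\equiv q$ when $p\leq q\leq p$. A forcing is \emph{$\rho$-closed} if decreasing sequences of length less than $\rho$ have lower bounds. It has \emph{$\rho$-covering} if the range of every sequence of ordinals of length less than $\rho$ in the extension is contained in a ground model set of size less than $\rho$. If $h:\bQ\to\bP$ is a projection and $G$ is $\bP$-generic, the \emph{quotient} is $\{q;\ h(q)\in G\}$. The conditions of $\Coll(\nu,\chi)$ are the partial functions from $\nu$ to $\chi$ of size less than $\nu$.

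We use three standard lemmas.

\begin{lemma}[Easton]\label{easton}
Let $\rho$ be regular and uncountable, let $\bE$ be $\rho$-c.c. and let $\bD$ be $\rho$-closed.
\begin{enumerate}
\item If $O\subseteq\bE\times\bD$ is dense open, then so is the set of $d\in\bD$ for which $\{e;\ (e,d)\in O\}$ is dense.
\item $\bE$ is $\rho$-c.c. in $V[D]$, every sequence of ordinals of length less than $\rho$ in $V[E][D]$ lies in $V[E]$, and $\bE\times\bD$ has $\rho$-covering.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{absorb}
{\rm (See \cite[\S14]{Cummings})} If $\nu$ is regular, $\eta^{<\nu}=\eta>\nu$, and $\bT$ is separative, $\nu$-closed and of size at most $\eta$, then $\bT\times\Coll(\nu,\eta)$ is forcing equivalent to $\Coll(\nu,\eta)$.
\end{lemma}

\begin{lemma}\label{minimal}
If $\kappa$ is supercompact and $\eta\geq\kappa$, there is $j:V\to M$ with critical point $\kappa$ such that $j(\kappa)>\eta$, ${}^\eta M\subseteq M$, and $\kappa$ is not $\eta$-supercompact in $M$.
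\end{lemma}

The last embedding is given by a normal measure on $[\eta]^{<\kappa}$ for which $j(\kappa)$ is least.

\begin{definition}
Let $\theta$ be inaccessible. The \emph{Silver product} $\bS(\theta,X)$ consists of the partial functions $a:X\times\theta\to2$ of size at most $\theta$ such that $\{\delta;\ (\xi,\delta)\in\dom(a)\}$ is nonstationary in $\theta$ for every $\xi\in X$. It is ordered by reverse inclusion. We call $\theta$ its \emph{height} and the elements of $X$ its \emph{columns}.
\end{definition}

This forcing is $\theta$-directed closed and factors along any partition of $X$ into two pieces. By the $\Delta$-system lemma it is $\rho$-Knaster for every inaccessible $\rho>\theta$. It adds distinct functions $x_\xi:\theta\to2$ for $\xi\in X$.

\section{The Strong and the Super Tree Properties}\label{sec:def}

\begin{definition}
Let $\kappa\geq\omega_2$ be regular and $\lambda\geq\kappa$. A \emph{$(\kappa,\lambda)$-tree} is a family $F=\langle F_z;\ z\in[\lambda]^{<\kappa}\rangle$ such that $F_z$ is a nonempty set of fewer than $\kappa$ functions from $z$ to $2$, and $f\restr z\in F_z$ whenever $z\subseteq u$ and $f\in F_u$.
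\begin{enumerate}
\item A \emph{branch} is a function $b:\lambda\to2$ with $b\restr z\in F_z$ for all $z$.
\item A \emph{level sequence} is a function $d$ with $d(z)\in F_z$ for all $z$. A branch $b$ is \emph{ineffable} for $d$ if $\{z;\ b\restr z=d(z)\}$ is stationary.
\item $\kappa$ has the \emph{strong tree property} if, for all $\lambda$, every $(\kappa,\lambda)$-tree has a branch. It has the \emph{super tree property} if, for all $\lambda$, every level sequence of every $(\kappa,\lambda)$-tree has an ineffable branch.
\end{enumerate}
\end{definition}

For a set of functions $Y$ we write $Y\restr z=\{f\restr z;\ f\in Y\}$. In an extension with $\kappa$-covering, the old $[\lambda]^{<\kappa}$ is cofinal in the new one. So an old tree generates a tree of the extension with the same branches, and we identify the two.

The next two lemmas are known; see \cite{Mitchell, UngerCF, UngerSing}. We prove the second in the form that we need.

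\begin{lemma}\label{square}
If $\bB\times\bB$ is $\kappa$-c.c., then $\bB$ adds no branches to $(\kappa,\lambda)$-trees.
\end{lemma}

\begin{lemma}[Silver, Unger]\label{closed}
Let $\rho\leq\kappa$ be regular, with $2^\chi\geq\kappa$ for some $\chi<\rho$. Let $\bE$ be $\rho$-c.c. and $\bC$ be $\rho$-closed. If $F\in V[E]$ is a $(\kappa,\lambda)$-tree, then every branch of $F$ in $V[E][C]$ lies in $V[E]$.
\end{lemma}

\begin{proof}
Take $\chi$ least, so that $2^{<\chi}<\kappa$. Suppose $(e,c)$ forces that $\dot b$ is a branch not in $V[E]$. Given $e'\leq e$ and $c^0,c^1\leq c$, we can extend all three so that $(e',c^0)$ and $(e',c^1)$ force opposite values of $\dot b$ at some point. Indeed, first find two extensions of $c^0$ that disagree at a point, then decide that point below $c^1$. Repeating this along a maximal antichain below $e$, we see that every $c'\leq c$ has extensions $c^0,c^1$ such that $e$ forces them to disagree somewhere in a fixed set of size less than $\rho$.

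Iterate this to get conditions $c_v$ for $v\in{}^{\leq\chi}2$, and let $z\in[\lambda]^{<\kappa}$ contain all the points used. In $V[E]$ with $e\in E$, extend each $c_x$, for $x\in({}^\chi2)^V$, to decide $\dot b\restr z$. This gives $\kappa$ distinct elements of $F_z$, a contradiction.
\end{proof}

The following proposition is not used later, but it explains why we avoid Cohen forcing. It is in the spirit of Hamkins' superdestructibility theorem \cite{Hamkins}.

\begin{proposition}\label{obstruction}
Let $\omega_2\leq\kappa\leq\lambda$ be regular. Then $\Add(\omega,\lambda)*\dot\Add(\lambda,1)$ forces that the strong tree property fails at $\kappa$.
\end{proposition}

\begin{proof}
View the two generics as functions $A,g:\lambda\to2$, and let $A^\xi$ be $A$ with its value at $\xi$ changed. For $\alpha<\lambda$ choose an $\Add(\omega,\lambda)$-name $\dot t_\alpha\in V$ for a function from $\alpha$ to $2$ with $\dot t_\alpha^A=g\restr\alpha$. Put $f_\alpha(\xi)=\dot t_\alpha^{A^\xi}(\xi)$. Two names for $g\restr\alpha$ are forced equal by a finite part of $A$, which is also a part of $A^\xi$ for all but finitely many $\xi$. So, modulo finite, the $f_\alpha$ cohere and do not depend on the chosen names. The finite modifications of their restrictions form a $(\kappa,\lambda)$-tree.

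Suppose $(p,\dot q_0)$ forces that $\dot b$ is a branch. We may assume that $\dot q_0$ has a fixed length $\xi_0$ above $\dom(p)$. Given $\dot q_n$ of length $\xi_n$, take a name $\dot r$ for an extension of $\dot q_n$, of a fixed length $\xi_{n+1}>\xi_n$, that decides $\dot b(\xi_n)$. Let $\dot\epsilon$ name the value decided. If $A(\xi_n)=0$, let $\dot q_{n+1}^A=\dot r^A$. Otherwise, let $\dot q_{n+1}^A$ be $\dot q_n^A$ followed by $1-\dot\epsilon^{A^{\xi_n}}$ and then by zeros, up to length $\xi_{n+1}$.

Let $\dot q$ name the union of the $\dot q_n$, of length $\alpha$. Below $(p,\dot q)$ it is a name for $g\restr\alpha$. Hence $b(\xi_n)\neq f_\alpha(\xi_n)$ for all but finitely many $n$ with $A(\xi_n)=0$. There are infinitely many such $n$, a contradiction.
\end{proof}

\section{The Forcing}

Let $\Omega$ be the least inaccessible limit of supercompact cardinals, and let $S$ be the set of supercompact cardinals below $\Omega$. After iterating Laver's preparation \cite{Laver}, as in \cite{Apter}, we may assume that the supercompactness of each $\kappa\in S$ is indestructible under $\kappa$-directed closed forcing. The cardinal $\Omega$ is still inaccessible, and the limit points of $S$ below $\Omega$ are singular.

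Let $K$ consist of $\omega$, the elements of $S$, the limit points of $S$ below $\Omega$, and the successors of these limit points. Enumerate $K$ increasingly as $\langle\kappa_\alpha;\ \alpha<\Omega\rangle$. We will turn $\kappa_\alpha$ into $\aleph_\alpha$, so we call $\mu$ a \emph{fixed point} if $\kappa_\mu=\mu$. For $\nu\in K$, let $\nu^*$ be the next element of $K$. If $\nu$ is regular, then $\nu^*\in S$.

Let $\mu$ be $0$ or a fixed point. Put $\alpha_0=0$ in the first case and $\alpha_0=\mu+1$ in the second, and let
$$\tau_n=\kappa_{\alpha_n},\qquad \alpha_1=\alpha_0+1,\qquad \alpha_{n+2}=\alpha_{n+1}+\tau_n+2.$$
The $\tau_n$ converge to the next fixed point above $\mu$, and $\tau_n\in S$ for $n\geq1$. We call the cardinals $\tau_n$, for all $\mu$, the \emph{bases}. We write $\tau'$ for the base following a base $\tau$.

\begin{lemma}\label{bases}
\leavevmode
\begin{enumerate}
\item If $\nu\in K$ is regular, uncountable and not the successor of a fixed point, there is a unique base $\tau$ with $\tau<\nu\leq\tau'$.
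\item If $\pi<\Omega$ is a limit point of $K$, then for unboundedly many $\nu\in S\cap\pi$ there is a base $\tau\in S$ with $\cf(\pi)<\tau<\nu<\tau'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is clear. If $\pi$ is a fixed point, the second holds with $\nu=\tau_n^*$, for any $\tau_n\in(\cf(\pi),\pi)$ with $n\geq1$. Otherwise $\tau_{n+1}<\pi<\tau_{n+2}$ for some $\mu$ and $n$. Then $\cf(\pi)\leq\tau_n$, so every $\nu\in S\cap(\tau_{n+1},\pi)$ works.
\end{proof}

For a base $\tau$, let $\theta_\tau$ be the least measurable cardinal above $\tau$. Then $\theta_\tau<\tau^*$ and $\Diamond_{\theta_\tau}$ holds. Let $X_\tau=[\tau^*,(\tau')^*)$ and $\bS_\tau=\bS(\theta_\tau,X_\tau)$, computed in $V$. The sets $X_\tau$ are pairwise disjoint.

Say that $\gamma$ has \emph{level} $\nu$ if $\nu\in K$ is regular and $\nu\leq\gamma<\nu^*$. For such $\gamma$, let $\ell(\gamma)$ be the least strong limit cardinal $\chi<\nu^*$ such that $\cf(\chi)>\gamma$ and $\gamma$ is not $\chi$-supercompact. If there is none, let $\ell(\gamma)=\gamma$.

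\begin{definition}
For $\delta\leq\Omega$, the conditions of $\bP_\delta$ are the pairs $r=(a,q)$ such that
\begin{enumerate}
\item the \emph{Silver part} $a$ belongs to the full product $\prod_\tau\bS(\theta_\tau,X_\tau\cap\delta)$;
\item for every $\gamma<\delta$ of some level $\nu$, $q(\gamma)$ is a $\bP_\gamma$-name for an element of $\Coll(\nu,\ell(\gamma))$, computed in the extension by $\bP_\gamma$;
\item for every $\nu$, $q(\gamma)$ is trivial for all but fewer than $\nu$ many $\gamma$ of level $\nu$.
\end{enumerate}
We let $r\restr\gamma$ be the restriction of $r$ to the columns and stages below $\gamma$. We put $r'=(a',q')\leq r$ if $a'$ extends $a$ and $r'\restr\gamma\force q'(\gamma)\supseteq q(\gamma)$ for all $\gamma$. Finally $\bP=\bP_\Omega$.
\end{definition}

We regard any part of a condition as a condition, by giving the other coordinates trivial values. The forcing at each coordinate is separative. Hence a condition belongs to a generic filter $G$ exactly when each of its coordinates is contained in the corresponding generic function.

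We need some stronger orders on the same set. For $\delta\leq\Omega$, let $r'\leq_\delta r$ if $a'$ extends $a$ and, for all $\gamma$,
$$r'\restr\min(\gamma,\delta)\force_{\bP_\gamma}q'(\gamma)\supseteq q(\gamma).$$
Thus $\leq_\Omega$ is $\leq$, and $\leq_0$ is the \emph{term order}, under which $\bP$ is a product of its coordinates.

\begin{lemma}[Mixing]\label{mix}
Let $\delta\leq\epsilon$ and $r'\leq_\epsilon r$. By changing only the collapse coordinates $\gamma\geq\delta$ of $r'$, we can obtain $r''\equiv_\epsilon r'$ which extends $r$ in the term order at those coordinates. In particular, the identity is a projection from $(\bP,\leq_\delta)$ to $(\bP,\leq_\epsilon)$.
\end{lemma}

\begin{proof}
Let $q''(\gamma)$ name $q'(\gamma)$ if this contains $q(\gamma)$, and $q(\gamma)$ otherwise.
\end{proof}

Let $\rho\in S$, and let $\tau$ be the largest base below $\rho$. Put $\bA_\rho=\bS(\theta_\tau,X_\tau\setminus\rho)$ and $\bL_\rho=\bP_\rho\times\bA_\rho$. The remaining coordinates are the collapses of level at least $\rho$ and the Silver products of height greater than $\rho$. Let $\bU_\rho$ be their product under the term order. Then $\bL_\rho\times\bU_\rho$ projects onto $(\bP,\leq_\rho)$, hence onto $\bP$.

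\begin{lemma}\label{factor}
For $\rho\in S$, the forcing $\bL_\rho$ is $\rho$-Knaster, also under $\leq_0$, and $\bU_\rho$ is $\rho$-closed. For every regular uncountable $\chi\in K$, the forcing $(\bP,\leq_0)$ has $\chi$-covering. Hence so do all its projections.
\end{lemma}

\begin{proof}
We prove this for every $\bP_\delta$ by induction on $\delta$. In particular the levels are still regular at the earlier stages, which gives the closure of $\bU_\rho$.

Let $\rho=\nu^*$. We have $|\bP_\gamma|<\rho$ for $\gamma<\rho$, and a condition mentions at most $\nu$ columns and stages in $[\nu,\rho)$. By pressing down on the points of cofinality $\nu^+$, any $\rho$ conditions of $\bP_\rho$ include $\rho$ many with a common initial part and disjoint remainders. These are pairwise $\leq_0$-compatible. So $\bL_\rho$ is $\rho$-Knaster, and Lemma \ref{easton} gives $\rho$-covering.

Now let $\chi=\pi^+$ with $\pi$ singular. A set of size $\pi$ is the union of $\cf(\pi)$ smaller sets. Cover each of them by a ground model set of size less than $\pi$, and then cover the sequence of covers.
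\end{proof}

\begin{lemma}\label{arithmetic}
Let $G$ be $\bP$-generic. In $V[G]$, $\Omega$ is inaccessible and $\aleph_\alpha=\kappa_\alpha$ for $\alpha<\Omega$. Below $\Omega$, SCH holds and the uncountable strong limit cardinals are the fixed points.
\end{lemma}

\begin{proof}
The elements of $K$ are preserved by Lemma \ref{factor}, and all other infinite cardinals below $\Omega$ are collapsed. For $\rho\in S$, the sequences of ordinals of length less than $\rho$ are added by $\bL_\rho$, whose size is below the next fixed point. So $\Omega$ is inaccessible and the fixed points are strong limit cardinals. For a base $\tau$ we have $|\theta_\tau|=\tau$, so $2^\tau\geq(\tau')^*$. Hence there are no other strong limit cardinals.

If $\pi<\Omega$ is singular, then $2^\pi=\pi^+$ in $V$ by Solovay's theorem. Covering then gives $\pi^{\cf(\pi)}=\pi^+\cdot2^{\cf(\pi)}$ in $V[G]$.
\end{proof}

\section{Generic Embeddings}\label{sec:emb}

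Fix a base $\tau$ and a regular $\nu\in K$ with $\tau<\nu\leq\tau'$. Put $\kappa=\nu^*$ and $\theta=\theta_\tau$. Thus $\theta<\tau^*\leq\nu$, and $[\tau^*,\kappa)\subseteq X_\tau$. Let $\bar\theta<\kappa$ be the height of $\bA_\kappa$. It is $\theta$ if $\nu<\tau'$, and $\theta_{\tau'}$ if $\nu=\tau'$. Let $\bA^>$ be the product of the $\bS_{\tau_0}$ of height greater than $\kappa$.

Let $\bT$ be the set of collapse parts of conditions on $[\kappa,\Omega)$. We order it in $V[G_\kappa]$ by letting $t'\leq t$ if some element of $G_\kappa$ forces $t'(\gamma)\supseteq t(\gamma)$ for all $\gamma$. It is separative. It is also $\kappa$-directed closed. Indeed, by the chain condition a small directed set is contained in a small ground model set, which bounds the supports, and we take names for the coordinatewise unions. We have
$$(\bP,\leq_\kappa)\simeq(\bP_\kappa*\dot\bT)\times\bA_\kappa\times\bA^>.$$
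Throughout, $H$ is a generic filter for this forcing, with components $G_\kappa,T,A_\kappa,A^>$, and $G$ is the $\bP$-generic filter that it induces.

\begin{lemma}\label{embedding}
Let $\eta>|\bP|$ be a strong limit cardinal with $\cf(\eta)>\kappa$. There are a forcing $\bB=\bS(\theta,Y)\times\bS(\bar\theta,Y)$ in $V$, and an $\bA^>\times\bP_\kappa$-name $\dot\bC$ for a $\nu$-closed forcing, with the following property. If $B\times C$ is $\bB\times\bC$-generic over $V[H]$, then in an extension of $V[H][B][C]$ there is an elementary $j:V[G]\to M^*$ with critical point $\kappa$ and $j(\kappa)>\eta$ such that, for every $x\in V[G]$ of size at most $\eta$,
\begin{enumerate}
\item $j[x]\in M^*$;
\item $\{y\in x;\ j(y)\in R\}\in V[H][B][C]$ for every $R\in M^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cardinal $\kappa$ is supercompact in $V'=V[A^>]$, and $V'_\kappa=V_\kappa$. Take $j:V'\to M$ as in Lemma \ref{minimal}. Since $\eta$ is a strong limit, $\kappa$ is $\chi$-supercompact in $M$ for all $\chi<\eta$. So $j(\ell)(\kappa)=\eta$.

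The iteration $j(\bP_\kappa)$ begins with $\bP_\kappa$. All its later stages have level $\nu$, and all its later columns have height $\theta$. By mixing, it is a projection of
$$\big(\bP_\kappa*(\dot\Coll(\nu,\eta)\times\dot\bT')\big)\times\bS(\theta,[\kappa,j(\kappa))),$$
where $\bT'\in M[G_\kappa]$ is defined like $\bT$ from the stages in $(\kappa,j(\kappa))$. By $\nu$-covering and the closure of $M$, the forcing $\bC=\Coll(\nu,\eta)\times\bT'$ is $\nu$-closed in $V'[G_\kappa]$. By Lemma \ref{absorb} in $M[G_\kappa]$, it is equivalent to $\bT\times\bC$. For a large enough ordinal $Y$ we therefore obtain, from $G_\kappa$, $T$, $C$ and the first factor of $B$, a $j(\bP_\kappa)$-generic filter $G^*\supseteq G_\kappa$ with $T\in M[G^*]$.

The conditions of $\bA_\kappa$ have size less than $\kappa$. So $j(\bA_\kappa)$ is the product of the copy $j[\bA_\kappa]$ and a Silver product of height $\bar\theta$. The second factor of $B$ then completes $j[A_\kappa]$ to a $j(\bA_\kappa)$-generic filter $A^*$ over $M[G^*]$.

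Lift $j$ to $V'[G_\kappa]$. The set $j[T]\in M[G^*]$ is directed and has size less than $j(\kappa)$. Force with $j(\bT)$ below a lower bound of it to get $T^*$. Then $j$ lifts to $j:V[H]\to M[G^*][A^*][T^*]$. Restrict it to $V[G]$, and let $M^*$ be the image of $V[G]$ as a class.

Since $V'\subseteq V[G]$, we have $j\restr\eta\in M\subseteq M^*$, which gives (1). By Lemma \ref{easton} in $M[G^*]$, every subset of $\eta$ in $M^*$ lies in $M[G^*][A^*]\subseteq V[H][B][C]$, which gives (2).
\end{proof}

Suppose that $\chi\geq\kappa$ is regular in $V[G]$, that $\lambda\geq\chi$, and that $\lambda<\eta$. Let
\begin{equation}\label{seed}
y^*=\bigcup\{j(z);\ z\in([\lambda]^{<\chi})^{V[G]}\}.
\end{equation}
For every club $E\subseteq[\lambda]^{<\chi}$ in $V[G]$, the set $j[E]\in M^*$ is a directed subset of $j(E)$ of size less than $j(\chi)$, with union $y^*$. So $y^*\in j(E)$. Hence any $Z\in V[G]$ with $y^*\in j(Z)$ is stationary.

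\section{The Super Tree Property at Successors of Regular Cardinals}

We keep the notation of \S\ref{sec:emb}. The embedding will give a branch in $V[H]$, and the main task is to bring it down to $V[G]$. The filter $H$ knows the values of the collapse terms at Silver generics other than the actual one. We show that a branch depending on this information would produce too many nodes on a single level.

\begin{theorem}[First Preservation Theorem]\label{fusion}
If $F\in V[G]$ is a $(\kappa,\lambda)$-tree, then every branch of $F$ in $V[H]$ lies in $V[G]$.
\end{theorem}

\begin{proof}
We write $\force_\kappa$ for forcing with $(\bP,\leq_\kappa)$. Let $\dot F$ be a $\bP$-name for a $(\kappa,\lambda)$-tree. Suppose that $\bar r$ forces, in the sense of $\force_\kappa$, that $\dot b$ is a branch of $\dot F$ not in $V[G]$. We write conditions as $r=(s,a,d,t)$, where
\begin{itemize}
\item $s=r\restr\tau^*$ and $a\in\bS_\tau$;
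\item $d$ consists of the collapse coordinates in $[\tau^*,\kappa)$, together with the $\bS_{\tau'}$-part if $\nu=\tau'$;
\item $t\in\bU_\kappa$.
\end{itemize}
There are fewer than $\kappa$ possible $s$. Under $\leq_0$, the pairs $(a,d)$ form a $\kappa$-c.c. forcing, the $d$ form a $\theta^+$-closed forcing, and the $t$ form a $\kappa$-closed forcing.

A \emph{fork} below $r=(s,a,d,t)$ is a pair of conditions $r^i=(s',a',d',t^i)$, for $i<2$, such that
\begin{itemize}
\item $s'\leq s$ and $(a',d',t^i)\leq_0(a,d,t)$;
\item $r^0\equiv r^1$ in $(\bP,\leq)$;
\item for some $\beta<\lambda$, $r^i\force_\kappa\dot b(\beta)=i$ for both $i$.
\end{itemize}
We call $s'$ its \emph{stem}.

There is a fork below every $r\leq_\kappa\bar r$. To see this, take $G$ containing $r$. As $\dot b$ is forced to be new, there are $p^0,p^1\leq_\kappa r$ in $G$ forcing opposite values at some $\beta$. Let $p\leq p^0,p^1$. Mixing above $\kappa$ gives $r^i\equiv p$ with $r^i\leq_\kappa p^i$, both with the same Silver part and the same restriction to $\kappa$ as $p$. Mixing above $\tau^*$, now with respect to $r^i\leq_\kappa r$, turns them into a fork.

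Our first claim fixes the stem.

\begin{claim}\label{stem}
There is $r_0=(s,a_0,d_0,t_0)\leq_\kappa\bar r$ such that there is a fork with stem $s$ below every $(s,a,d,t)\leq_0r_0$.
\end{claim}

\begin{proof}
Let $\bar r=(\bar s,\bar a,\bar d,\bar t)$. For $s\leq\bar s$, let $O_s$ be the set of $(a,d,t)$ such that there is no fork with stem $s$ below $(s,a,d,t)$. If the claim fails, each $O_s$ is $\leq_0$-open and dense below $(\bar a,\bar d,\bar t)$. By Lemma \ref{easton} and closure, there is one $t\leq_0\bar t$ such that, for every $s$, the set of $(a,d)$ with $(a,d,t)\in O_s$ is dense below $(\bar a,\bar d)$.

Take a fork $(s,a,d,t^i)$ below $(\bar s,\bar a,\bar d,t)$, and strengthen $(a,d)$ so that $(a,d,t)\in O_s$. The pair is still a fork, and it has stem $s$ and lies below $(s,a,d,t)$. This is a contradiction.
\end{proof}

For $a\in\bS_\tau$ and $t,t'\in\bU_\kappa$, let $t|_at'\in\bU_\kappa$ have the same Silver part as $t$. At stage $\gamma$ it names $t(\gamma)$ if $a\restr\gamma$ is in the generic filter, and $t'(\gamma)$ otherwise. The second claim says that the values of the terms outside a fixed $a$ can be made irrelevant.

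\begin{claim}\label{local}
For every $(s,a,d,t)\leq_0r_0$ there is $t'\leq_0t$ with the following property. If $(s,a',d',t'')\leq_0(s,a,d,t')$ and $(s,a',d',t'')\force_\kappa\dot b(\beta)=i$, then $(s,a',d',t''|_at')\force_\kappa\dot b(\beta)=i$.
\end{claim}

\begin{proof}
Splitting each term according to whether $a\restr\gamma$ is in the generic filter gives a factorization $\bT\simeq\bT^{\rm on}\times\bT^{\rm off}$ in $V[G_\kappa]$. Suppose $(s,a,d,t)\in H$, and let $N=V[G_\kappa][A^>][T^{\rm on}]$. Then $G\in N[A_\kappa]$. The model $N$ lies between $V[G_\kappa]$ and its extension by $\bU_\kappa$. So, by Lemma \ref{easton}, $\bA_\kappa$ is $\kappa$-c.c. and $\bT^{\rm off}$ is $\kappa$-closed in $N$. Moreover $2^{|\theta|}\geq\kappa$ in $N$. By Lemma \ref{closed}, $b\in N[A_\kappa]$.

Thus densely many conditions below $(s,a,d,t)$ force $\dot b$ to be equal to a name that does not involve $\bT^{\rm off}$. Apply Lemma \ref{easton}(1) to $\bL_\kappa\times\bU_\kappa$, and combine these names along a maximal antichain of $\bL_\kappa$. We get $t'\leq_0t$ such that $(s,a,d,t')$ forces $\dot b$ to be equal to a single such name. This $t'$ is as required.
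\end{proof}

We now perform the fusion. Fix a diamond sequence $\langle(w_\alpha,v_\alpha);\ \alpha<\theta\rangle$, with $w_\alpha:\alpha\times\alpha\to2$ and $v_\alpha:\alpha\to2$, that guesses every pair of functions $w:\theta\times\theta\to2$ and $v:\theta\to2$ stationarily often. We build a $\leq_0$-decreasing sequence $r_\alpha=(s,a_\alpha,d_\alpha,t_\alpha)$ for $\alpha\leq\theta$, taking unions at limits. By bookkeeping we choose distinct columns $\xi_\epsilon\in X_\tau$, with $\xi_\epsilon$ chosen at step $\epsilon$, so that $\{\xi_\epsilon;\ \epsilon<\theta\}$ contains all the columns of all the $a_\alpha$. Let
$$P_\alpha=\{\xi_\epsilon;\ \epsilon<\alpha\}\times(\alpha+1).$$
Define $u_\alpha:P_\alpha\to2$ by $u_\alpha(\xi_\epsilon,\delta)=w_\alpha(\epsilon,\delta)$ for $\delta<\alpha$, and $u_\alpha(\xi_\epsilon,\alpha)=0$. Call $\alpha$ \emph{active} if $u_\alpha$ is compatible with $a_\alpha$. If $\alpha$ is not active, let $r_{\alpha+1}=r_\alpha$. If it is, we choose $r_{\alpha+1}$, a point $\beta_\alpha<\lambda$ and $t_\alpha^0,t_\alpha^1\leq_0t_0$ such that
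\begin{enumerate}
\item $a_{\alpha+1}\restr P_\alpha=a_\alpha\restr P_\alpha$;
\item $r_{\alpha+1}\leq t_\alpha^0$ and $r_{\alpha+1}\leq t_\alpha^1$ in $\bP$;
\item $(s,a_{\alpha+1}\cup u_\alpha,d_{\alpha+1},t_\alpha^i)\force_\kappa\dot b(\beta_\alpha)=i$;
\item if $\alpha'<\alpha$ is active and $v_{\alpha'}{}^\frown i\subseteq v_\alpha$, then $t_\alpha^0,t_\alpha^1\leq_0t_{\alpha'}^i$.
\end{enumerate}

To do this, let $t$ be the union of $t_0$ and the terms $t^i_{\alpha'}$ mentioned in (4). These terms form a chain, and $r_\alpha\leq t$ by (2). By mixing we may strengthen $t$ in the term order so that $(s,a_\alpha,d_\alpha,t)\equiv r_\alpha$. Put $a=a_\alpha\cup u_\alpha$, and let $t'$ be given by Claim \ref{local} for $(s,a,d_\alpha,t)$. By Claim \ref{stem} there is a fork $(s,a',d',t^i)$ below $(s,a,d_\alpha,t')$, at some point $\beta_\alpha$. Let
$$t_\alpha^i=t^i|_at',\qquad a_{\alpha+1}=a_\alpha\cup(a'\setminus u_\alpha),\qquad d_{\alpha+1}=d'.$$
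Then (1), (3) and (4) hold.

We check that the two conditions $p^i=(s,a_{\alpha+1},d',t_\alpha^i)$ are equivalent in $\bP$. They agree below $\kappa$ and have the same Silver part. Suppose they are equivalent up to $\gamma\geq\kappa$, and let $G_\gamma$ contain their restrictions. If $a\restr\gamma\notin G_\gamma$, both have the value of $t'(\gamma)$ at $\gamma$. If $a\restr\gamma\in G_\gamma$, then $G_\gamma$ contains the restrictions of the two conditions of the fork. The values of $p^0$ and $p^1$ at $\gamma$ are then those of $t^0(\gamma)$ and $t^1(\gamma)$, which are equal.

Since $p^0\leq r_\alpha$, mixing gives $t_{\alpha+1}\leq_0t_\alpha$ with $r_{\alpha+1}\equiv p^0$. So (2) holds, and the step is complete.

The union $a_\theta$ is a condition. Indeed, by (1), a point $(\xi_\epsilon,\delta)$ with $\delta>\epsilon$ can enter the domain only at a step before $\delta$. So each column of $a_\theta$ is contained, up to a bounded set, in a diagonal union of nonstationary sets. Hence $r_\theta\in\bP$. Let $z$ be the set of all the $\beta_\alpha$.

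From now on $G$ is a generic filter containing $r_\theta$.

\begin{claim}\label{code}
For every $\zeta\in[\tau^*,\kappa)$ there is $f\in F_z$ such that $f(\beta_\alpha)=x_\zeta(\alpha)$ for all active $\alpha$ with $u_\alpha\in G$ and $v_\alpha\subseteq x_\zeta$.
\end{claim}

\begin{proof}
Define $t^\zeta\in\bU_\kappa$ in $V$ as follows. It has the same Silver part as $t_\theta$. At stage $\gamma$ it names the union of $t_0(\gamma)$ and those $t_\alpha^i(\gamma)$ for which $v_\alpha{}^\frown i\subseteq\dot x_\zeta$. This is legitimate by (4), since $\zeta<\kappa\leq\gamma$. By (2), $r_\theta\leq t^\zeta$, so $p=(s,a_\theta,d_\theta,t^\zeta)\in G$.

Force with the quotient below $p$ to get a filter $H$ inducing $G$. Since $x_\zeta$ is decided by $G_\kappa$, the filter $H$ contains the condition in (3), with $i=x_\zeta(\alpha)$, for every $\alpha$ as in the claim. So $f=\dot b^H\restr z$ works.
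\end{proof}

For $f\in F_z$, define $h_f:\theta\to2$ by $h_f(\alpha)=f(\beta_\alpha)$ if $\alpha$ is active, and $h_f(\alpha)=0$ otherwise. There are fewer than $\kappa$ such functions. By Lemmas \ref{easton} and \ref{factor}, they all lie in $V[G_\zeta][A_\kappa]$ for some $\zeta\in[\tau^*,\kappa)$. We take $\zeta$ above all the $\xi_\epsilon$ that are less than $\kappa$. Note that $x_\zeta$ is $\bS(\theta,\{\zeta\})$-generic over this model.

Let $\dot h$ be a $\bP_\zeta\times\bA_\kappa$-name for a function from $\theta$ to $2$. Let $(p,y)$ be a condition of $\bP_\zeta\times\bA_\kappa\times\bS(\theta,\{\zeta\})$ whose $\bS_\tau$-part $a$ extends $a_\theta$. Let $w(\epsilon,\delta)=a(\xi_\epsilon,\delta)$ and $v(\delta)=y(\zeta,\delta)$, with value $0$ where these are undefined. For club many $\alpha$, we have $(\zeta,\alpha)\notin\dom(y)$ and $(\xi_\epsilon,\alpha)\notin\dom(a)$ for all $\epsilon<\alpha$. Pick such an $\alpha$ at which $(w,v)$ is guessed. Then $u_\alpha$ is compatible with $a$, so $\alpha$ is active. Extend $p$ to contain $u_\alpha$ and to decide $\dot h(\alpha)=i$, and extend $y$ to contain $v_\alpha{}^\frown(1-i)$.

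By genericity, for every $f\in F_z$ there is an active $\alpha$ with $u_\alpha\in G$, $v_\alpha\subseteq x_\zeta$ and $h_f(\alpha)\neq x_\zeta(\alpha)$. This contradicts Claim \ref{code}, and completes the proof of the theorem.
\end{proof}

\begin{theorem}\label{regular}
In $V[G]$, $\kappa$ has the super tree property.
\end{theorem}

\begin{proof}
Let $d\in V[G]$ be a level sequence for a $(\kappa,\lambda)$-tree $F$. Take $j$ as in Lemma \ref{embedding}, with $\eta>\lambda$, and $y^*=j[\lambda]$ as in \eqref{seed}. Define $b(\alpha)=j(d)(y^*)(j(\alpha))$. Since $j(F_z)=j[F_z]$ for every $z$, the function $b$ is a branch of $F$. It lies in $V[H][B][C]$.

We first remove $C$. Let $\bE$ be the product of the factors of $\bA_\kappa\times\bB$ of height $\theta$. Let $N$ be the extension of $V[A^>][G_\kappa][T]$ by the remaining factors, if there are any; these have height $\theta_{\tau'}>\tau^*$. Thus $V[H][B]=N[E]$. By mixing, $N$ is contained in an extension of $V$ by the product of $\bP_{\tau^*}\times\bS(\theta,[\tau^*,\kappa))$ with a $\tau^*$-closed forcing. The generic filter for the first of these two factors is part of $G_\kappa$. So, by Lemma \ref{easton}, $\bC$ is $\tau^*$-closed and $\bE$ is $\tau^*$-c.c. in $N$. Also $2^{|\theta|}\geq\kappa$ in $N$, and $V[H][B]$ has $\kappa$-covering over $V$. Lemma \ref{closed} gives $b\in V[H][B]$.

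Next, $\bB\times\bB$ is $\kappa$-c.c. in $V[H]$, so $b\in V[H]$ by Lemma \ref{square}. Finally, $b\in V[G]$ by Theorem \ref{fusion}. As $j(b)\restr y^*=j(d)(y^*)$, the branch $b$ is ineffable for $d$.
\end{proof}

\section{The Super Tree Property at Successors of Singular Cardinals}

Fix a limit point $\pi<\Omega$ of $K$, and let $\sigma=\cf^V(\pi)$. Call $\nu\in S\cap\pi$ \emph{suitable} if $\sigma<\tau<\nu<\tau'$ for a base $\tau\in S$. By Lemma \ref{bases}, suitable cardinals are unbounded in $\pi$.

For suitable $\nu$ we use the notation of \S\ref{sec:emb}. Here $\kappa=\nu^*<\pi$ and $\bar\theta=\theta$. We call $V[H][B][C]$ a \emph{$\nu$-extension} of $V[G]$. It has $\nu$-covering over $V$, because it is contained in an extension by $\bL_\nu\times\bB$, which is $\nu$-c.c., times $\bU_\nu$ and the term forcing for $\dot\bC$, which are $\nu$-closed. Similarly, $\bB$ is $\tau^*$-c.c. in $V[G]$.

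Let $F\in V[G]$ be a $(\pi^+,\lambda)$-tree, and let $Z=([\lambda]^{\leq\pi})^{V[G]}$.

\begin{definition}
In an extension of $V[G]$, a \emph{coherent system of ultrafilters} on $F$ is a sequence $\langle\cU_z;\ z\in Z\rangle$ such that
\begin{enumerate}
\item $\cU_z$ is an ultrafilter on $\mathcal P(F_z)\cap V[G]$;
\item if $\langle U_i;\ i<\sigma\rangle\in V[G]$ has union $F_z$, then some $U_i$ is in $\cU_z$;
\item if $z\subseteq u$ and $Y\in\cU_u$, then $Y\restr z\in\cU_z$.
\end{enumerate}
\end{definition}

\begin{theorem}[Second Preservation Theorem]\label{narrow}
Let $\nu$ be suitable, and let $\langle\cU_z;\ z\in Z\rangle$ be a coherent system of ultrafilters on $F$ in a $\nu$-extension. Then there are $\chi<\pi$ and a sequence $\langle Y_z;\ z\in Z\rangle\in V[G]$ such that $Y_z\in\cU_z$ and $|Y_z|\leq\chi$ for all $z$.
\end{theorem}

\begin{proof}
By (2), every $\cU_z$ has an element of size less than $\pi$. The least such size increases with $z$, by (3). By $\nu$-covering, any $\sigma$ elements of $Z$ have an upper bound in $Z$. So there is $\chi_0<\pi$ such that every $\cU_z$ has an element of size at most $\chi_0$.

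Suppose some condition forces this, and also forces that the conclusion fails. We work below that condition throughout. Fix in $V$ an increasing sequence $\langle\rho_i;\ i<\sigma\rangle$ of elements of $S$ above $\chi_0$ and $\kappa$, cofinal in $\pi$.

Over $V[G][B]$, the $\nu$-extension is generic for the quotient $\bQ=(\bT\cap G)\times\bC$. We represent its elements by pairs $q=(t,\dot c)\in V$. We write $q'\leq_0q$ if $t'\leq_0t$ and $\force\dot c'\leq\dot c$. Three facts will be used.
\begin{itemize}
\item[(a)] A $\leq_0$-decreasing sequence in $V$ of length less than $\tau$ has a $\leq_0$-lower bound that belongs to $\bQ$ whenever all its terms do. For this we take the union in the first coordinate.
\item[(b)] By mixing, every extension of $q$ in $\bQ$ is equivalent to a $\leq_0$-extension of $q$.
\item[(c)] Since $\bL_\tau$ is a complete subforcing of $\bP_\kappa$, we can combine $\leq_0$-extensions of $q$ along an antichain of $\bL_\tau$ into a single $\leq_0$-extension.
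\end{itemize}

\begin{claim}\label{wide}
In $V[G][B]$, for every $q\in\bQ$ and $i<\sigma$ there are $z\in Z\cap V$, conditions $q_\xi\leq_0q$ in $\bQ$ and pairwise disjoint sets $Y_\xi\subseteq F_z$, for $\xi<\rho_i$, such that $q_\xi\force Y_\xi\in\dot\cU_z$.
\end{claim}

\begin{proof}
There is $z$ such that $q$ forces no set of size less than $\rho_i$ into $\dot\cU_z$. Otherwise we could choose such a set for every $z$, and enlarge these sets, by the chain condition of $\bB$, to a sequence in $V[G]$. Then $q$ would force the conclusion of the theorem. By (3) and covering we may take $z\in V$.

We choose $q_\xi$ and $Y_\xi$ by induction, with $|Y_\xi|\leq\chi_0$. The union of the earlier sets is contained in some $U\in V[G]$ with $U\subseteq F_z$ and $|U|<\rho_i$. Some extension of $q$ forces $U\notin\dot\cU_z$. A further extension forces into $\dot\cU_z$ a particular subset of $F_z\setminus U$ of size at most $\chi_0$. Now apply (b).
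\end{proof}

Write $\bU_\tau=\bS_\tau\times\bD$. Let $D$ be $\bD$-generic, and work in $N=V[D]$. This model has the same sequences of ordinals of length less than $\tau$ as $V$. Put $\bE=\bL_\tau$ and $\bA=\bS_\tau\times\bB$. An $\bE\times\bA$-generic filter over $N$ determines $G$ and $B$.

In $N$, the forcing $\bE$ is $\tau$-c.c. and $\bA$ is $\tau$-closed. Moreover $\bE\times\bA$ is $\tau^*$-c.c. in $N$. Indeed, its product with the level $\tau$ part of $\bD$ is $\tau^*$-Knaster in $V$, and the rest of $\bD$ is $\tau^*$-closed.

Let $W$ be the tree of sequences $w$ of length less than $\sigma$ with $w(i)<\rho_i$ for all $i$. It has size $\pi$. For $w\in W$ we define $a_w\in\bA$ and $q_w$, decreasing along $W$ in $\bA$ and in $\leq_0$ respectively, such that $a_w$ forces $q_w\in\dot\bQ$ in $\bE\times\bA$. At limit levels we use (a).

Given $w$ of length $i$, let $\dot z_w$, $\dot q_{w,\xi}$ and $\dot Y_{w,\xi}$ name the objects given by Claim \ref{wide} for $q_w$ and $i$. For each $\xi<\rho_i$, Lemma \ref{easton} gives $a_{w^\frown\xi}\leq a_w$ which decides $\dot q_{w,\xi}$ along a maximal antichain of $\bE$. The antichain and the values have size less than $\tau$, so they lie in $V$. By (c) we obtain $q_{w^\frown\xi}\leq_0q_w$ such that $a_{w^\frown\xi}$ forces that $q_{w^\frown\xi}$ belongs to $\dot\bQ$ and is equivalent to $\dot q_{w,\xi}$.

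By the chain condition and $\pi^+$-covering, there is $u\in([\lambda]^{\leq\pi})^V$ containing all the possible values of all the $\dot z_w$. Let $\langle\dot U_i;\ i<\sigma\rangle$ name a sequence in $V[G]$ with union $F_u$ and with $|U_i|<\rho_i$.

We now choose a path $f$ through $W$. Suppose $w=f\restr i$ has been chosen. The sets $\dot Y_{w,\xi}$ are forced by $a_w$ to be disjoint, so fewer than $\rho_i$ of them meet $\dot U_i\restr\dot z_w$. By the chain condition there is $\xi<\rho_i$ such that $a_w$ forces $\dot Y_{w,\xi}$ to be disjoint from $\dot U_i\restr\dot z_w$. Let $f(i)=\xi$.

Since $\sigma<\tau$, there are lower bounds $a$ for the $a_{f\restr i}$ and $q$ for the $q_{f\restr i}$, the latter as in (a). Take a generic filter for $\bE\times\bA$ containing $a$. Then $q\in\bQ$, and by (3) it forces $U_i\notin\dot\cU_u$ for every $i<\sigma$. This contradicts (2).
\end{proof}

\begin{coroll}\label{nonew}
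If $\nu$ is suitable, every branch of $F$ in a $\nu$-extension lies in $V[G]$.
\end{coroll}

\begin{proof}
Apply the theorem to the principal ultrafilters given by a branch $b$. We get $\chi<\pi$ and a condition in the quotient over $V[G]$ below which, for every $z$, the set $Y_z$ of possible values of $b\restr z$ has size at most $\chi$.

Suppose that every $z$ has a superset $u\in Z$ for which the restriction map $Y_u\to Y_z$ is not injective. Iterate this $\chi^+$ times in $V[G]$, and let $u$ be the union. Each step separates a new pair of elements of $Y_u$, which is impossible. So for some $z$ all these maps are injective, and $b$ is definable in $V[G]$ from $b\restr z$.
\end{proof}

\begin{theorem}\label{singular}
In $V[G]$, $\pi^+$ has the super tree property.
\end{theorem}

\begin{proof}
Let $d\in V[G]$ be a level sequence for $F$. Take $j:V[G]\to M^*$ from Lemma \ref{embedding}, for some suitable $\nu$ and with $\eta>\lambda$. Let $y^*=\bigcup j[Z]$ and $d^*=j(d)(y^*)$. The sets
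$$\cU_z=\{Y\in\mathcal P(F_z)\cap V[G];\ d^*\restr j(z)\in j(Y)\}$$
form a coherent system of ultrafilters in the $\nu$-extension. Let $\chi$ and $\vec Y=\langle Y_z;\ z\in Z\rangle$ be given by Theorem \ref{narrow}.

\begin{claim}
In $V[G]$ there are $z_0\in Z$ and a set $\cB$ of fewer than $\pi$ branches of $F$ such that, for every $z\supseteq z_0$, there is $u\supseteq z$ with $(Y_u\restr z)\cap Y_z\subseteq\cB\restr z$.
\end{claim}

\begin{proof}
This is a statement about $V[G]$, so we may prove it in another extension. Let $k$ be an embedding from Lemma \ref{embedding} for a suitable $\nu_1>\chi$, and let $u^*=\bigcup k[Z]$. The set $k(\vec Y)_{u^*}$ has at most $\chi$ elements. For each such element $f$, let
$$Z_f=\{z\in Z;\ f\restr k(z)\in k(Y_z)\},\qquad b_f(\alpha)=f(k(\alpha))\quad(\alpha<\lambda).$$
By Lemma \ref{embedding}(2), these objects form a sequence of length at most $\chi$ in the $\nu_1$-extension.

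Since $k(Y_z)=k[Y_z]$, for $z\in Z_f$ we have $b_f\restr z\in Y_z$ and $f\restr k(z)=k(b_f\restr z)$. So if $Z_f$ is cofinal in $Z$, then $b_f$ is a branch, and $b_f\in V[G]$ by Corollary \ref{nonew}. If $Z_f$ is not cofinal, fix $z_f\in Z$ with no superset in $Z_f$. By $\nu_1$-covering, there is a set $\cB\in V[G]$ of fewer than $\nu_1$ branches containing every $b_f$ of the first kind. There is also $z_0\in Z$ containing every $z_f$.

For $z\supseteq z_0$ we get $(k(\vec Y)_{u^*}\restr k(z))\cap k(Y_z)\subseteq k(\cB\restr z)$. The claim follows by elementarity.
\end{proof}

By coherence, $\cB\restr z\in\cU_z$ for all $z\supseteq z_0$. Enlarge $z_0$ so that distinct elements of $\cB$ differ on $z_0$. For each $z\supseteq z_0$, some $b\in j(\cB)$ agrees with $d^*$ on $j(z)$. This $b$ is determined by $d^*\restr j(z_0)$, so it does not depend on $z$. Hence $d^*=b\restr y^*$.

It follows that $\{z\in Z;\ d(z)\in\cB\restr z\}$ is stationary in $V[G]$. As $|\cB|<\pi^+$, a single element of $\cB$ agrees with $d$ on a stationary set.
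\end{proof}

We can now prove the theorem stated in the introduction.

\begin{theorem}
In $V[G]_\Omega$, which is a model of ZFC $+$ SCH, the uncountable strong limit cardinals are the fixed points of the aleph function. A regular cardinal above $\aleph_1$ has the super tree property there if and only if it is not the double successor of a fixed point.
\end{theorem}

\begin{proof}
The first assertion is Lemma \ref{arithmetic}. Every regular uncountable cardinal of this model is a successor. Successors of singular cardinals have the super tree property by Theorem \ref{singular}. If $\nu$ is regular, uncountable and not the successor of a fixed point, then $\nu^+$ has it by Lemma \ref{bases} and Theorem \ref{regular}. For $\lambda<\Omega$, the instances of the property are absolute between $V[G]$ and $V[G]_\Omega$. Finally, if $\mu$ is a fixed point, then $2^\mu=\mu^+$, so there is a $\mu^{++}$-Aronszajn tree by Specker's theorem.
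\end{proof}

\section{Conclusions}

The super tree property can hold at all regular cardinals at which it is not refuted by SCH and Specker's theorem. The remaining part of the global problem concerns the double successors of strong limit cardinals. To include them, SCH would have to fail above cardinals with the strong tree property, and we do not know whether this can happen at all of them at once. Lambie-Hanson \cite{LH} showed that a closely related narrow system property does imply SCH above the cardinal where it holds.

The fixed points enter our proof only through Lemma \ref{bases}(2), which keeps the cofinality of each singular cardinal below the closure of the Silver product that crosses it. It is natural to ask whether the strong limit cardinals can be made sparser still. For example, can every regular cardinal in $(\aleph_1,2^{\aleph_0}]$ have the super tree property while the continuum is arbitrarily large?

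\end{document}
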